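\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\ga}{\gamma}
\newcommand{\fy}{\varphi}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
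\newcommand{\gec}{\gtrsim}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Global dynamics with large radiation]{Global dynamics above the ground state for the energy-critical Schr\"odinger equation with general data and large radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing quintic Schr\"odinger equation for arbitrary data in $\dot H^1(\R^3)$. Nakanishi and Roy classified the radial solutions with energy at most slightly above that of the ground state, assuming finite mass for blow-up. We remove the symmetry and the mass condition, and we restrict only the part of the energy which is not radiated. Every global solution has a radiation field. If the remaining energy is at most slightly above that of the ground state, then the solution scatters, or it stays close to the sum of a ground state and the radiation. Near the ground states plus an outgoing free wave of any size, a $C^1$ hypersurface separates scattering from finite time blow-up. The main tool is a virial inequality whose weight is determined by the solution through a family of planar obstacle problems.
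\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the equation
\begin{equation}\label{NLS}
 i\p_tu+\De u+|u|^4u=0,\qquad u(t)\in\dot H^1:=\dot H^1(\R^3).
\end{equation}
No symmetry or decay is assumed. We write $\|\fy\|:=\|\na\fy\|_{L^2}$ and $\LR{\fy,\psi}:=\Re\int\na\fy\cdot\na\bar\psi$. A solution is a strong solution as in \cite{CaW,KM}, with maximal interval $I(u)=(T_-(u),T_+(u))$. It conserves
\[
 E(u):=\tfrac12\|u\|^2-\tfrac16\|u\|_{L^6}^6,
\]
and it \emph{scatters} (forward) if $T_+(u)=\I$ and $e^{-it\De}u(t)$ converges in $\dot H^1$ as $t\to\I$. The stationary solution $W(x):=(1+|x|^2/3)^{-1/2}$ optimizes the Sobolev inequality \cite{Au,Ta}. The symmetries
\[
 S\fy(x)=e^{i\vartheta}r^{-1/2}\fy((x-y)/r)
\]
generate from it the manifold $\cW$ of ground states, and we call $r$ the scale of $SW$. Put
\[
 d(\fy):=\dist_{\dot H^1}(\fy,\cW),\quad B_\de(\cW):=\{d<\de\},\quad \cH^\ep:=\{\fy\in\dot H^1\mid E(\fy)<E(W)+\ep^2\}.
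\]

The following is known.
\begin{itemize}
\item If $E(u)\le E(W)$ and $\|u\|<\|W\|$, then $u$ scatters in both directions unless it is the special solution $W^-$ up to symmetry. This is due to Kenig--Merle \cite{KM} and Duyckaerts--Merle \cite{DM} for radial data. For general data it is due to Su--Zhao \cite{SZ} (see also \cite{CH}) and Chen--Wang \cite{CW}.
\item If $E(u)\le E(W)$ and $\|u\|>\|W\|$, and $u$ is radial or has finite variance, then $u$ blows up in finite time in both directions unless it is $W^+$ up to symmetry \cite{KM,DM,MMYZZ}. The finite mass condition in the radial case was removed by Ma, Miao, Yang, Zhang and Zheng \cite{MMYZZ}.
\item For radial solutions in $\cH^\ep$, Nakanishi and Roy \cite{NR} proved that an $O(\ep)$ neighborhood of $\cW$ is visited during at most one interval of time. Outside it the solution scatters or, if it has finite mass, blows up, according to a sign. (Their equation is the complex conjugate of \eqref{NLS}.)
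\end{itemize}

The theorem of \cite{NR} thus has three restrictions: symmetry, finite mass, and a total energy at most slightly above $E(W)$. Our main result has none of them. Let $\cS_0:=\{\psi\mid\widehat\psi\in C_c^\I(\R^3\setminus\{0\})\}$.

\begin{thm}\label{T1}
There are absolute constants $\ep_\star,C>0$ such that the following holds for every solution $u$ of \eqref{NLS} defined on $[0,\I)$.
\begin{enumerate}
\item $\int_0^T\|u(t)\|^2dt=O(T)$ as $T\to\I$, and there is $u_+\in\dot H^1$ such that $\LR{e^{-it\De}u(t),\psi}\to\LR{u_+,\psi}$ as $t\to\I$ for all $\psi\in\cS_0$.
\item Put $E_+:=E(u)-\frac12\|u_+\|^2$ and suppose that $E_+<E(W)+\ep_\star^2$. Then either $u$ scatters, or $E_+\ge E(W)$ and
\[
 \limsup_{t\to\I}d\big(u(t)-e^{it\De}u_+\big)\le C\sqrt{E_+-E(W)}.
\]
\end{enumerate}
\end{thm}

No a priori bound on $u$ is assumed, and $E(u)$ can be arbitrarily large. The next theorem shows that scattering, trapping and blow-up all occur near $\cW$ in the presence of any amount of radiation, and it describes how they are arranged.

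\begin{thm}\label{T2}
There are absolute constants $\de_\star,C>0$, with $C\de_\star\ll1$, such that for every $\phi\in\dot H^1$ and all sufficiently large $t_0$ the following holds. The set $e^{it_0\De}\phi+B_{\de_\star}(\cW)$ is the disjoint union of two non-empty open sets $\cO_\pm$ and a non-empty $C^1$ hypersurface $\cM$, which is their common relative boundary. Moreover:
\begin{enumerate}
\item if $u(t_0)\in\cO_+$, then $u$ scatters;
\item if $u(t_0)\in\cO_-$, then $T_+(u)<\I$;
\item if $u(t_0)\in\cM$, then $d(u(t)-e^{it\De}\phi)\le C\de_\star$ for $t_0\le t<T_+(u)$.
\end{enumerate}
\end{thm}

When no radiation is subtracted, the proof of Theorem \ref{T1} gives \cite[Theorem 1.1]{NR} in its original form for all data in $\dot H^1$.

\begin{thm}\label{T3}
For $0<\ep\le\ep_\star$ there is a relatively closed set $\cX_\ep\subset\cH^\ep$, with $\cW\subset\cX_\ep\subset B_{C\ep}(\cW)$, such that $\Theta(\fy):=\operatorname{sign}(\|W\|-\|\fy\|)$ is a continuous map from $\cH^\ep\setminus\cX_\ep$ to $\{\pm1\}$. For each solution in $\cH^\ep$, the set $\{t\mid u(t)\in\cX_\ep\}$ is empty or an interval. If $u(t)\notin\cX_\ep$ near $T_\pm(u)$, then $u$ scatters in that direction when $\Theta(u(t))=+1$ there, and $T_\pm(u)$ is finite when $\Theta(u(t))=-1$ there.
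\end{thm}

These results stop short of soliton resolution near $\cW$. We do not prove that $E_+=E(W)$ in the second alternative of Theorem \ref{T1}, and we do not decide which solutions on $\cM$ are global. Concentration of a ground state in finite time does occur for \eqref{NLS}; see \cite{Kim} and the references there.

\medskip
We turn to the method. As in \cite{NS,NR}, the classification rests on an ejection lemma and a one-pass lemma. The difficulty is the region $\|u\|>\|W\|$. There the solution may consist of any number of bubbles, of arbitrarily small mass and large speed, so no fixed cut-off localizes the virial identity.

We use instead that a bubble of scale $r$ has mass $\gec r^2$. After integration along one coordinate, its density is therefore $\gec1$ at every scale. For each such planar density we solve an obstacle problem, whose solution has constant Laplacian wherever the density is large and has a one-sided Hessian bound. Averaging over the three coordinate planes gives a weight $a$ with $\De a\approx1$ on all bubbles and $\na^2a\le3/4$ everywhere. These two properties suffice up to, and slightly above, the energy $E(W)$. Since $a$ comes from a concave maximization, the main term produced by its motion has a favorable sign. The weight is only $C^{1,1}$, so we regularize the virial functional by the heat flow, and we make the resulting error small by averaging over many density levels.

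Several ingredients have earlier sources. A virial weight adapted to the mass, obtained by a constrained projection and a logarithmic average, was introduced by Yang \cite{Y} for the cubic equation with finite mass, using half-space masses; see also \cite{Y2}. Our obstacle problem is a variant of partial balayage \cite{GS}. Anisotropic dilations in the sharp Sobolev inequality were used on the scattering side in \cite{SZ,CW}, and the comparison of exiting solutions with $W^-$ follows \cite{DM,CW}. Theorem \ref{T2} is modeled on the result of Krieger, Nakanishi and Schlag \cite{KNS} for the wave equation. The radiation is defined by a weak limit as in Tao \cite{Tao}. The preprints \cite{SZ,CW} enter the proofs only through Lemma \ref{L:scat}.

\section{Notation and known results}
We write $\|\cdot\|_p$ for the $L^p$ norm and $\fM$ for the Hardy--Littlewood maximal operator. Implicit constants are absolute unless stated otherwise. Put
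\[
 f(\fy):=|\fy|^4\fy,\qquad j(\fy):=2\Im(\bar\fy\na\fy),\qquad D(\fy):=\|\fy\|^2-\|W\|^2.
\]
\emph{Rescaling by $R$} means $u\mapsto R^{1/2}u(R^2t,Rx)$. For $\fy\in L^6$, the norm of $R^{1/2}\fy(R\,\cdot)$ in $L^2+L^6$ decreases to $0$ as $R\to\I$.

\subsection{Local theory}
A solution with finite $L^{10}_{t,x}$ norm up to $T_+$ scatters, and $H^\I$ regularity persists \cite{CaW,KM}. For an interval $J$, put
\[
 \|u\|_{X(J)}:=\|\na u\|_{L^{10}(J;L^{30/13})},\quad
 \|z\|_{Z(J)}:=\|z\|_{X(J)}+\|\na z\|_{L^4(J;L^3)}+\|z\|_{L^\I(J;L^{6,2})},
\]
where $L^{6,2}\supset\dot H^1$ is the Lorentz space. These norms are scale invariant. For every free wave $z=e^{it\De}\phi$ with $\phi\in\dot H^1$, we have $\|z\|_{Z([T,\I))}\to0$ as $T\to\I$.

The Strichartz estimate, applied on subintervals as in \cite[Theorem 2.14]{KM}, gives the following.

\smallskip\noindent\textbf{(P)} Let $U$ be a solution on $J\ni t_0$ with $\|U\|_{L^{10}(J\times\R^3)}+\sup_J\|U\|\le B$, let $z$ be a free wave, and let $u$ be a solution. If $\nu:=\|(u-z-U)(t_0)\|+\|z\|_{X(J)}$ is small in terms of $B$, then $J\subset I(u)$ and $\sup_J\|u-z-U\|+\|u-z-U\|_{X(J)}\le C(B)\nu$.

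\smallskip
Since $f$ is a polynomial, the solution then depends smoothly on $u(t_0)$, with bounds depending only on $B$.

\subsection{The linearized flow}
Let $\cT$ be the tangent space of $\cW$ at $W$, let $e^{t\cA}$ be the linearized flow at $W$, and put
\[
 \cQ(v):=\int|\na v|^2-5W^4(\Re v)^2-W^4(\Im v)^2.
\]
Then $E(W+v)=E(W)+\frac12\cQ(v)+O(\|v\|^3)$. We use the following facts \cite{Rey,DM}.
\begin{itemize}
\item $\cQ$ has null space $\cT$ and index one, and $\cQ(v)\ge c\|v\|^2-C\LR{W,v}^2$ for $v\perp\cT$. The flow $e^{t\cA}$ preserves $\cQ$ and fixes $\cT$ pointwise.
\item There are $\mu>0$ and Schwartz functions $g_+$ and $g_-=\overline{g_+}$ with $\cA g_\pm=\pm\mu g_\pm$ and $\omega(g_+,g_-)\ne0$, where $\omega(v,v'):=\Re\int iv\overline{v'}$. They can be normalized by $\|g_+\|=1$ and $\LR{W,g_+}>0$.
\item There are solutions $W^\pm$ of energy $E(W)$ with $W^\pm(t)=W\pm e^{-\mu t}g_-+O(e^{-3\mu t/2})$ in $\dot H^1$ as $t\to\I$. The solution $W^-$ is global and scatters backward.
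\end{itemize}
Put $\la_\pm(v):=\omega(v,g_\mp)/\omega(g_\pm,g_\mp)$. Then $\la_\pm\circ\cA=\pm\mu\la_\pm$, and $\la_\pm=0$ on $\cT$. The space $\{\la_+=\la_-=0\}$ is $\cQ$-orthogonal to the span of $g_\pm$, on which $\cQ$ is indefinite. Hence $\cQ\ge0$ on that space. As $\cQ$ is a compact perturbation of $\|\cdot\|^2$, it is equivalent there to $\dist(\cdot,\cT)^2$. It follows that, for $t\ge0$,
\begin{gather}
 \cQ(v)\ge c\dist(v,\cT)^2-C\la_+(v)^2-C\la_-(v)^2,\label{coer}\\
 \|e^{t\cA}v-e^{\mu t}\la_+(v)g_+\|\lec(1+t)\|v\|.\label{lin}
\end{gather}
For \eqref{lin}, note that if $\la_\pm(v)=0$, then $e^{t\cA}v$ is bounded modulo $\cT$, so its increments over unit times are bounded.

Reversing and translating $W^\pm$ in time, we get solutions $U^\al$, for small $\al\in\R$, with $U^0=W$ and
\begin{equation}\label{Ual}
 U^\al(t)=W+\al e^{\mu t}g_++O(|\al e^{\mu t}|^{3/2})\qquad(t\le0).
\end{equation}

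\subsection{Inequalities}
The subscripts $s$, $2s$, $ks$ denote the heat flow: $\fy_s:=e^{s\De}\fy$. Here $k\ge1$ is an absolute constant, fixed in Lemma \ref{L:k}. We write $\iint$ for $\int_0^\I\!\int\cdots dx\,ds$.

If $\p^{(1)},\p^{(2)},\p^{(3)}$ are partial derivatives of total order two, $1<p_i\le\I$ and $\sum1/p_i=1$, then
\begin{equation}\label{CM}
 \Big|\iint(\p^{(1)}\fy^1)_{ks}(\p^{(2)}\fy^2)_s(\p^{(3)}\fy^3)_s\Big|\lec\prod_i\|\fy^i\|_{p_i}.
\end{equation}
This is the Coifman--Meyer theorem \cite{CM}, since the symbol is a quadratic monomial divided by $k|\xi_1|^2+|\xi_2|^2+|\xi_3|^2$.

For a.e.\ $x$, the average of $|\fy(x)-\fy(y)|$ over $y\in B(x,r)$ is $O(r\,\fM\na\fy(x))$. If $|\fy(y)|\le|\fy(x)|$, then
\[
 |f(\fy(x))-f(\fy(y))|\lec|\fy(x)|^4\min(|\fy(x)|,|\fy(x)-\fy(y)|).
\]
Summing over dyadic values of $|x-y|$, we obtain
\begin{equation}\label{Besov}
 \int_{\R^6}\frac{|f(\fy(x))-f(\fy(y))|}{|x-y|^{7/2}}dx\,dy\lec\int|\fy|^{9/2}(\fM\na\fy)^{1/2}\lec\|\fy\|^2+\|\fy\|_6^6.
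\end{equation}
The left side controls $\|\Phi*f(\fy)\|_1$ for any Schwartz function $\Phi$ of mean zero. So the $L^\I$ decay of free waves gives, for every solution $u$ and $\psi\in\cS_0$,
\begin{equation}\label{rad}
 \Big|\frac d{dt}\LR{u(t),e^{it\De}\psi}\Big|\le C_\psi(1+|t|)^{-3/2}\big(\|u\|^2+\|u\|_6^6\big).
\end{equation}

\section{Proof of the main theorem}
Given a solution $u$ and a free wave $z$, we always write
\begin{equation}\label{cE}
 w:=u-z,\qquad\cE(t):=\tfrac12\|w\|^2-\tfrac16\|u\|_6^6=E(u)-\LR{u,z}+\tfrac12\|z\|^2.
\end{equation}
The first proposition is the core of the paper. Its proof occupies Sections \ref{S:plane}--\ref{S:virial}.

\begin{prop}[Virial inequality]\label{P:vir}
There are an absolute constant $C$ and a continuous non-decreasing function $c_V:(0,\I)\to(0,\frac1{10})$ such that for all $\ka,\beta\in(0,1)$ there is $\eta>0$ with the following properties. Let $u$ be a solution on $J=[t_a,t_b]$ with $\|u(t_a)\|_{L^2+L^6}<\eta$.
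\begin{enumerate}
\item If $\int_J\|u\|dt<1$, then $\int_J(\|u\|^2-30E(u))dt\le\beta(\|u(t_a)\|+\|u(t_b)\|)$.
\item For all $M,\de>0$ there is $\zeta=\zeta(\ka,\beta,M,\de)>0$ such that the following holds. If $\|z\|\le M$, $\|z\|_{Z(J)}\le\zeta$, $\int_J\|w\|dt<1$, and $D(w)>0$ and $\cE<E(W)+c_V(\ka)/2$ on $J$, then
\[
 \int_{J\cap\{D(w)>\ka\}}c_V(D(w))\|w\|^2dt\le C\int_{J\cap\{D(w)\le\ka\}}d(w)\,dt+\de+b(t_a)+b(t_b).
\]
Here $b:=\beta\|u\|$. At an endpoint where $D(w)<1$ one may instead take $b:=Cd(w)$.
\end{enumerate}
\end{prop}

It is important that $\eta$ does not depend on $M$. Part (1) leads to the next bound, proved in Section \ref{S:global}.

\begin{prop}[Averaged bound]\label{P:avg}
There is an absolute constant $\eta_0>0$ such that if $T_+(u)=\I$ and $\|R^{1/2}u(t_0,R\,\cdot)\|_{L^2+L^6}<\eta_0$, then
\[
 \int_{t_0}^t\|u\|^2dt'\lec(1+\|u(t_0)\|^2)(t-t_0+R^2)\qquad(t\ge t_0).
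\]
\end{prop}

We call $(u,z)$ \emph{$\ep$-admissible} on an interval $J\subset I(u)$ if
\[
 \cE\le E(W)+\ep^2\ \text{ on }J,\qquad\|z\|_{Z((\inf J,\I))}\le\zeta_0(\ep,\|z\|).
\]
The function $\zeta_0(\ep,M)>0$ is chosen in Section \ref{S:onepass}, and it satisfies $\zeta_0\ll\ep^2$. Hence
\begin{equation}\label{Ew}
 t\in J,\ \|w(t)\|\le\|W\|+1\implies E(w(t))\le E(W)+2\ep^2.
\end{equation}
If $u\in\cH^\ep$, then $(u,0)$ is $\ep$-admissible on $I(u)$. The dynamics near $\cW$ is described by the next proposition, proved in Section \ref{S:eject}.

\begin{prop}[Ejection]\label{P:ej}
There are absolute constants $\de_X\ll1\ll C_1$ and a function $\ell:\dot H^1\to[0,\de_X]$, invariant under the symmetries and continuous on $\cH^{\de_X}$, with $\ell\lec d$ and the following properties. Let $(u,z)$ be $\ep$-admissible on $J$, with $C_1\ep<\de_X$, and put $\ell(t):=\ell(w(t))$.
\begin{enumerate}
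\item $\ell(t)$ is continuous. Where $\ell<\de_X$ we have $d(w)\lec\ell+\ep$. Where $\ell\ge C_1\ep$ we have $|D(w)|\ge\ell/C_1$.
\item Suppose that $\ep\le\ell(t_0)<\de_X$, and that $\ell\ge\ell(t_0)$ on a right neighborhood of $t_0$ in $J$. Let $\tilde W$ be the ground state nearest to $w(t_0)$, and let $r$ be its scale. Then, for $t\ge t_0$ in $J$ and until $\ell$ reaches $\de_X$,
\[
 \mu/2\le r^2\p_t\log\ell\le2\mu,\qquad\|w(t)-\tilde W\|\lec\ell(t).
\]
The same holds with time reversed.
\item If $J=[t_0,T_+(u))$, then $\ep\le\ell<\de_X$ cannot hold on all of $J$.
\end{enumerate}
\end{prop}

The last two propositions are proved in Sections \ref{S:onepass} and \ref{S:far}.

\begin{prop}[One-pass]\label{P:one}
There is an absolute constant $\ep_B\in(0,\de_X/C_1)$ such that if $\ep\le\ep_B$ and $(u,z)$ is $\ep$-admissible on $J$, then $\{t\in J\mid\ell(t)\le C_1\ep\}$ is empty or an interval.
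\end{prop}

\begin{prop}[Asymptotic behavior]\label{P:far}
There is an absolute constant $\ep_\star\in(0,\ep_B)$ with the following property. Let $\ep\le\ep_\star$, and let $(u,z)$ be $\ep$-admissible on $[t_0,T_+(u))$ with $\ell>C_1\ep$ there, so that $D(w)$ has a constant sign. If $D(w)<0$, then $u$ scatters. If $D(w)>0$, then $T_+(u)<\I$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T1}]
Proposition \ref{P:avg} with large $R$ gives the first assertion. Since $\|u\|_6^6=3\|u\|^2-6E(u)$, the right side of \eqref{rad} is then integrable on $[0,\I)$. So $\LR{e^{-it\De}u(t),\psi}$ has a limit. This limit is bounded by $\|\psi\|\liminf\|u(t)\|<\I$, and so it defines $u_+\in\dot H^1$.

Suppose that $u$ does not scatter. Take any $\ep\in(0,\ep_\star]$ with $E_+<E(W)+\ep^2$, and let $z=e^{it\De}\phi$ with $\phi\in\cS_0$ close to $u_+$. By \eqref{cE},
\[
 \cE(t)\to E_++\tfrac12\|\phi-u_+\|^2<E(W)+\ep^2,
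\]
so $(u,z)$ is $\ep$-admissible on some $[t_0,\I)$. By Propositions \ref{P:one} and \ref{P:far}, we have $\ell\le C_1\ep$, and hence $d(w)\lec\ep$, for all large $t$. Letting $\phi\to u_+$ and taking the infimum over $\ep$, we get
\[
 \limsup_{t\to\I}d(u(t)-e^{it\De}u_+)^2\lec\max(E_+-E(W),0).
\]
In particular $u$ is bounded. Thus $e^{-it\De}u(t)\rightharpoonup u_+$ in $\dot H^1$, and $E(u(t)-e^{it\De}u_+)\to E_+$. If $E_+<E(W)$, the distance would tend to $0$ and this limit would equal $E(W)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $\cX_\ep:=\{\fy\in\cH^\ep\mid\ell(\fy)\le C_1\ep\}$. Apply Propositions \ref{P:ej}--\ref{P:far} with $z=0$ to $u(t)$ and to $\overline{u(-t)}$.
\end{proof}

\section{An obstacle problem in the plane}\label{S:plane}
All functions in this section are real and defined on $\R^2$. Let
\[
 \cK:=\{h\in L^1\mid0\le h\le1,\ \De h\ge-1,\ \na^2h\le\tfrac1{10}\},\qquad h^*(y):=\sup_x\Big(h(x)-\frac{|x-y|^2}{20}\Big).
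\]
Every $h\in\cK$ lies in $C^{1,1}\cap H^1$, and
\begin{equation}\label{hbd}
 -\tfrac{11}{10}\le\na^2h\le\tfrac1{10},\qquad|\na h|^2\le h/5,\qquad\|h\|_\I^2\lec\|h\|_1.
\end{equation}
The second bound follows from $h\ge0$ and Taylor's formula, and it implies the third. For $\te>0$ and $0\le\si\in L^1\cap L^\I$, put
\[
 \Psi(h):=\int h\si-\te\int(3h^*-2h)-\frac\te2\|h\|_{H^1}^2.
\]
Let $\Omega$ be the union of all open discs on which the average of $\si$ exceeds $C_0\te$, where $C_0$ is a large absolute constant.

\begin{lem}\label{L:obs}
$\Psi$ has a unique maximizer $h$ on $\cK$, with the following properties.
\begin{enumerate}
\item $\te\|h\|_1+\frac\te2\|h\|_{H^1}^2\le\int h\si$. In particular, $h=0$ if $\si\le\te$.
\item If $\tilde h$ corresponds to $\tilde\si$, then $\te\|h-\tilde h\|_{H^1}^2\le\int(h-\tilde h)(\si-\tilde\si)$.
\item $|\{h>0\}|\lec\te^{-3}\|\si\|_3^3$.
\item If $\|h\|_\I<1$, then $\De h=-1$ in $\Omega$.
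\end{enumerate}
\end{lem}
\begin{proof}
We have $3h^*-2h\ge h^*\ge h$ and $\Psi(0)=0$. A maximizing sequence has a locally uniformly convergent subsequence, and its limit is a maximizer by Fatou's lemma. This also gives (1) and $h^*\in L^1$. Since $\Psi+\frac\te2\|\cdot\|_{H^1}^2$ is concave, $\Psi(g)\le\Psi(h)-\frac\te2\|g-h\|_{H^1}^2$ for all $g\in\cK$. Uniqueness and (2) follow.

To construct competitors, let $g$ be continuous, with $0\le g\le1$, $\De g\ge-1$ and $g^*\in L^1$. Put
\[
 \hat g(x):=\sup\sum_ip_i\big(g(x+y_i)-|y_i|^2/20\big),
\]
where the supremum is over finite convex combinations with $\sum p_iy_i=0$. Then $\hat g-|x|^2/20$ is the concave envelope of $g-|x|^2/20$. Hence $g\le\hat g\le g^*$, $\hat g^*=g^*$ and $\na^2\hat g\le\frac1{10}$. Also $\De\hat g\ge-1$, because $\hat g$ is a continuous supremum of functions with this property. So $\hat g\in\cK$, and
\begin{equation}\label{comp}
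 0\ge\Psi(\hat g)-\Psi(h)=\int(\hat g-h)\Big[\si+2\te-\frac\te2(1-\De)(\hat g+h)\Big]-3\te\int(g^*-h^*).
\end{equation}
The bracket lies between $\si$ and $\si+\frac{11}5\te$.

For (3), take $g=(h-t)_+$ with $t>0$. Then $g^*=(h^*-t)_+$ and $0\le h-\hat g\le\min(h,t)$. So \eqref{comp} gives $\int\min(h/t,1)(\frac45\te-\si)\le0$. Use $\si\le\te/2+4\si^3/\te^2$ and let $t\to0$.

For (4), let $Q$ be one of the discs defining $\Omega$. Let $v$ solve $-\De v=1+\De h\ge0$ in the doubled disc $2Q$, with zero boundary values, and extend it by $0$. Then $v\ge0$, and $g=h+tv$ is allowed for small $t>0$. The quotients $(g^*-h^*)/t$ are uniformly bounded and supported in a fixed compact set. At a point $y$ they are at most $v(x_t)$, where $x_t$ attains $g^*(y)$. Every limit point $x$ of $x_t$ as $t\to0$ attains $h^*(y)$, so it satisfies $y=x-10\na h(x)$. This map has Jacobian at most $144$ by \eqref{hbd}. The area formula therefore gives
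\[
 \limsup_{t\to0}\frac1t\int(g^*-h^*)\le144\int v.
\]
Since $\hat g-h\ge tv$, \eqref{comp} yields $\int v\si\le432\,\te\int v$.

The Green function of the unit disc satisfies $G(x,y)\gec1-|y|^2=4\int G(x',y)dx'$ for $|x|\le1/2$. Hence $\inf_Qv\gec|Q|^{-1}\int v$, and so $\int v\si\gec C_0\te\int v$. For large $C_0$ this forces $v=0$.
\end{proof}

\begin{lem}\label{L:sq}
Suppose that $\|h\|_\I<1$, and put $\varrho:=\dist(\cdot,\R^2\setminus\Omega)$. Let $g\in H^1$ be harmonic in $\Omega$. Then
\begin{gather}
 \si_s\lec\te(1+\varrho^2/s),\label{sq1}\\
 \iint|\De h_{ks}|^2\si_s\lec\int h\si,\label{sq2}\\
 \iint|\De g_{ks}|^2(1+\si_s/\te)^2\lec\|\na g\|_2^2.\label{sq3}
\end{gather}
\end{lem}
\begin{proof}
Since $h\ge0$ and $\De h=-1$ in $\Omega$, we have $\varrho^2\le4h$. On a disc not contained in $\Omega$ the average of $\si$ is at most $C_0\te$. So $\int_{B(x,r)}\si\lec\te(r+\varrho(x))^2$, which gives \eqref{sq1}.

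The same bound shows that $\si1_{\{\varrho^2<s\}}$ has averages $O(\te)$ on discs of radius $\sqrt s$. Therefore $\si_s\le C\te+(\si1_{\{\varrho^2\ge s\}})_s$. As $|\De h|\le1$, the left side of \eqref{sq2} is $O(\te\|\na h\|_2^2+\int\varrho^2\si)$, and \eqref{sq2} follows.

Let $A^r$ be the normalized indicator function of $B(0,r)$. The kernel of $e^{ks\De}$ equals $c_k\int_0^\I A^{q\sqrt s}q^3e^{-q^2/4k}dq$. The function $A^{q\sqrt s}*\De g$ vanishes where $\varrho>q\sqrt s$, and elsewhere $1+\si_s/\te\lec1+q^2$ by \eqref{sq1}. By Plancherel's theorem and $A^1\in L^2(\R^2)$,
\[
 \iint|A^{q\sqrt s}*\De g|^2=Cq^{-2}\|\na g\|_2^2.
\]
Minkowski's inequality in $q$ gives \eqref{sq3}.
\end{proof}

\section{Regularized virial functional}
For real $a\in H^1(\R^3)$ and $\fy\in H^\I$, define
\begin{equation}\label{V1}
 \cV_a(\fy):=2\sum_{m=1}^3\iint\na a_{ks}\cdot j(\p_m\fy_s).
\end{equation}
We have $(\De-\p_s)j(\fy_s)=2\sum_mj(\p_m\fy_s)$. Integrating $\p_s\int\na a_{ks}\cdot j(\fy_s)$ over $s>0$ therefore gives
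\begin{equation}\label{V2}
\begin{split}
 \cV_a(\fy)&=\int\na a\cdot j(\fy)+(k+1)\iint\na\De a_{ks}\cdot j(\fy_s)\\
 &=\int\na a\cdot j(\fy)-2(k+1)\iint\De a_{ks}\Im(\bar\fy_s\De\fy_s).
\end{split}
\end{equation}
We call $a$ a \emph{weight} if in addition $\na a\in L^3$ and $-\frac1{10}\le\na^2a\le\frac34$.

For a fixed weight, we differentiate $\cV_a$ along \eqref{NLS}, using \eqref{V1} for the linear part of the equation and \eqref{V2} for the nonlinear part. The result is $\p_t\cV_a(u)=F_a(u)$, where
\begin{align*}
 F_a(\fy)&:=4\cB_a(\fy)-\frac43\int\De a\,|\fy|^6+\mathcal C_a(\fy),\\
 \cB_a(\fy)&:=2\sum_m\iint(\na^2a_{ks})\na\p_m\fy_s\cdot\na\p_m\bar\fy_s+\frac12\iint\na\De a_{ks}\cdot\na|\na\fy_s|^2,\\
 \mathcal C_a(\fy)&:=2(k+1)\iint\na\De a_{ks}\cdot\Re\big(\bar\fy_s\na f(\fy)_s-\overline{f(\fy)_s}\,\na\fy_s\big).
\end{align*}
We use the same letters for quadratic forms and for their symmetric bilinear forms.

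\begin{lem}\label{L:k}
For real $n\in L^\I$, $\psi\in L^2$ and $k\ge1$,
\begin{equation}\label{Carl}
 \iint|\na n_{ks}|^2|\psi_s|^2\le\int n^2|\psi|^2+16\iint n_{ks}^2|\na\psi_s|^2.
\end{equation}
One can fix $k$ so that $|\cB_a(\fy)|\le\frac45\|\fy\|^2$ for all weights $a$.
\end{lem}
\begin{proof}
We have $\p_s(n_{ks}^2)=k\De(n_{ks}^2)-2k|\na n_{ks}|^2$ and $\p_s|\psi_s|^2\le\De|\psi_s|^2$. After integration by parts,
\[
 \p_s\int n_{ks}^2|\psi_s|^2\le-k\int|\na n_{ks}|^2|\psi_s|^2+16k\int n_{ks}^2|\na\psi_s|^2,
\]
which gives \eqref{Carl}.

Now split $\psi_s=\psi_{ks}+(\psi_s-\psi_{ks})$. For the first part use \eqref{Carl} with $k=1$. For the second, use $|\na n_{ks}|^2\lec\|n\|_\I^2/(ks)$ and $\int_0^\I\|\psi_s-\psi_{ks}\|_2^2\,ds/s\le\|\psi\|_2^2\log k$. The left side of \eqref{Carl} is then at most $Ck^{-1}(1+\log k)\|n\|_\I^2\|\psi\|_2^2$, with $C$ independent of $k$. Since $2\iint|\na^2\fy_s|^2=\|\fy\|^2$, the first term of $\cB_a$ is bounded by $\frac34\|\fy\|^2$, and the second by $\frac1{20}\|\fy\|^2$ if $k$ is large.
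\end{proof}

By \eqref{CM}, these functionals extend to $\dot H^1$, and
\begin{equation}\label{forms}
\begin{gathered}
 |\cV_a(\fy,\psi)|\lec\|\na a\|_3\|\fy\|\|\psi\|_6,\qquad|\cB_a(\fy,\psi)|\lec\|\na^2a\|_6\|\fy\|\|\na\psi\|_3,\\
 |\mathcal C_a(\fy)-\mathcal C_a(\psi)|\lec(\|\fy\|_6+\|\psi\|_6)^5\|\fy-\psi\|_6.
\end{gathered}
\end{equation}
The identity $F_a(\fy)=2\cV_a(\fy,i\De\fy+if(\fy))$ extends to $\fy\in\cW$ by truncation. So $F_a=0$ on $\cW$. Also $\cV_a=0$ on $\cW$, since ground states have constant phase. Hence, uniformly in the weight,
\begin{equation}\label{nearW}
 D(\fy)\le1\implies|F_a(\fy)|\lec d(\fy),\quad|\cV_a(\fy)|\lec\|\na a\|_3\,d(\fy).
\end{equation}

For $0<\nu<1$, we say that a weight $a$ is \emph{$\nu$-adapted} to $\fy$ if the following two conditions hold.
\begin{itemize}
\item[(A1)] Whenever $\int_{B(x,r)}|\fy|^2\ge\nu r^2$, there is a constant matrix $H$ of trace $1$ with $|\na^2a-H|\le\nu$ a.e.\ on $B(x,r)$.
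\item[(A2)] $|\na\De a_{ks}|\,((|\fy|^2)_{2s})^{1/2}\le\nu s^{-3/4}$ on $\R^3$ for all $s>0$.
\end{itemize}

\begin{lem}\label{L:ad}
If $a$ is $\nu$-adapted to $\fy\in\dot H^1$, then
\[
 F_a(\fy)\le4\cB_a(\fy)-\tfrac43\|\fy\|_6^6+C\nu^{2/3}(\|\fy\|^2+\|\fy\|_6^6).
\]
\end{lem}
\begin{proof}
Put $g:=\fM\na\fy$. On the balls in (A1) we have $|\De a-1|\lec\nu$. At almost every other point, $|\fy|\lec rg+(\nu/r)^{1/2}$ for all $r>0$, and so $|\fy|^6\lec\nu^2g^2$. This controls $\int(\De a-1)|\fy|^6$.

By (A2), the first part of $\mathcal C_a$ is $O(\nu\int_0^\I s^{-3/4}\|\na f(\fy)_s\|_1ds)$, and this integral is controlled by the left side of \eqref{Besov}. For the second part, (A2) gives
\[
 \int_0^\I|\na\De a_{ks}||\na\fy_s|\,ds\lec\int_0^\I\min(\nu s^{-5/4},s^{-1/2}g)\,ds\lec\nu^{2/3}g^{1/3}.
\]
Finally, $\int g^{1/3}\fM f(\fy)\lec\|\fy\|^{1/3}\|\fy\|_6^5\lec\|\fy\|^2+\|\fy\|_6^6$.
\end{proof}

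\begin{lem}\label{L:var}
For each $\ka>0$ there is $c>0$ such that $F_a(\fy)\le-2c\|\fy\|^2$ whenever $D(\fy)\ge\ka$, $E(\fy)\le E(W)+c$, and $a$ is $c$-adapted to $\fy$.
\end{lem}

The statement persists if $c$ is decreased or $\ka$ is increased. So we may take $c=c_V(\ka)<\frac1{10}$, continuous and non-decreasing in $\ka$.

\begin{proof}
\emph{Constant Hessians.} Let $H$ be symmetric, of trace $1$, with $-\frac1{10}\le H\le\frac34$. We claim that
\begin{equation}\label{const}
 \|\psi\|>\|W\|,\ E(\psi)\le E(W)\implies\int(1-H)\na\psi\cdot\na\bar\psi>2E(W).
\end{equation}
Diagonalize $H$. Summing $(H_m+\frac1{10})(H_m-\frac34)\le0$ over the eigenvalues gives $\sum H_m^2<1$. Recall that $\|W\|^2=3E(W)$, and write $\|\p_m\psi\|_2^2=(1+\al_m)E(W)$. Let $e_1,e_2,e_3$ be the elementary symmetric functions of $\al$, so that $e_1>0$. The sharp Sobolev inequality, optimized over dilations of the axes, gives $\|\psi\|_6^6\le3E(W)\prod(1+\al_m)$. Thus $E(\psi)\le E(W)$ implies $e_2+e_3\ge0$.

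Suppose that $e_2<0$. Then $e_3>0$, so after relabeling $\al=(\al_1,-x,-y)$, with $0<x,y<1$ and $\al_1>x+y$. But then $e_2+e_3=xy-\al_1(x+y-xy)<0$. Hence $e_2\ge0$, which means $|\al|\le e_1$. So $\sum(1-H_m)(1+\al_m)=2+e_1-\sum H_m\al_m>2$, proving \eqref{const}.

\emph{The general case.} Let $(\fy_n,a_n)$ be counterexamples with $c_n\to0$. By Lemmas \ref{L:k} and \ref{L:ad}, for large $n$,
\[
 F_{a_n}(\fy_n)\le\tfrac72\|\fy_n\|^2-\tfrac54\|\fy_n\|_6^6=\tfrac{15}2E(\fy_n)-\tfrac14\|\fy_n\|^2.
\]
So $\fy_n$ is bounded. By G\'erard's profile decomposition \cite{Ge}, along a subsequence there are non-zero $\psi^i$, each a weak limit of $\fy_n$ modulo symmetries, with
\[
 \sum\|\psi^i\|^2\le\lim\|\fy_n\|^2,\qquad\sum\|\psi^i\|_6^6=\lim\|\fy_n\|_6^6.
\]
Put $K(\fy):=\|\fy\|^2-\|\fy\|_6^6=6E(\fy)-2\|\fy\|^2$. Then $\sum K(\psi^i)\le-2\ka$ and $\sum E(\psi^i)\le E(W)$. Some profile $\psi$ has $K(\psi)<0$ and $E(\psi)\le E(W)$: take one with $E\le0$ if there is one, and otherwise any one with $K<0$. By the Sobolev inequality, $\|\psi\|>\|W\|$.

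All hypotheses are invariant under the symmetries, so we may assume that $\fy_n\rightharpoonup\psi$. Then (A1) applies to each large ball $B(0,r)$ once $n$ is large. So along a subsequence $\na^2a_n\to H$ in $L^\I_{\rm loc}$, with $H$ as above.

We claim that $\cB_{a_n}(\psi,v)\to\Re\int H\na\psi\cdot\na\bar v$, uniformly for $\|v\|\le1$. For the first term of $\cB$ this is dominated convergence. The second term is bounded by
\[
 \iint|\na\De(a_n)_{ks}|\big(|\na\psi_s||\na^2v_s|+|\na v_s||\na^2\psi_s|\big).
\]
By \eqref{Carl} for the function $\De a_n-1$, the factor $|\na\De(a_n)_{ks}||\na\psi_s|$ tends to $0$ in $L^2(dx\,ds)$. The factor $|\na\De(a_n)_{ks}||\na v_s|$ is bounded in $L^2(dx\,ds)$, and it tends to $0$ uniformly on compact subsets of $\R^3\times(0,\I)$. This proves the claim.

The forms $\mathcal G_n:=\|\cdot\|^2-\cB_{a_n}$ are non-negative, so $\mathcal G_n(\fy_n)\ge2\mathcal G_n(\psi,\fy_n)-\mathcal G_n(\psi)$. By the claim and \eqref{const}, $\liminf\mathcal G_n(\fy_n)>2E(W)$. Lemma \ref{L:ad} gives $F_{a_n}(\fy_n)\le8E(\fy_n)-4\mathcal G_n(\fy_n)+o(1)$. This has a negative upper limit, which is a contradiction.
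\end{proof}

\section{Virial inequality}\label{S:virial}
We now prove Proposition \ref{P:vir}. In part (1) we put $z=0$. The hypotheses on $u$ are open, and the conclusions pass to limits in $C(J;\dot H^1)$ by Fatou's lemma. So we may assume that $u\in C^1(J;H^\I)$.

Given $\ka$ and $\beta$, we choose small parameters in the order
\[
 \nu\ll c_V(\ka),\quad1/L\le\nu\ (L\in\mathbb N),\quad\te_0,\quad\ga,\quad\eta,\quad\zeta,
\]
each sufficiently small in terms of the earlier ones. Only $\zeta$ depends on $M$ and $\de$. Put $\te_l:=2^{-l}\te_0$ for $1\le l\le L$. We call $t$ \emph{good} if $\|\na z(t)\|_3\le\sqrt\zeta$. The other times have measure at most $\zeta^2$. In part (2) we have $|J|\lec1$, because $\|w\|>\|W\|$.

\subsection{The weight}
Fix $\chi:\R\to(0,\I)$ with $\chi(y)\sim e^{-|y|}$, $|\chi'|+|\chi''|+|\chi'''|\lec\chi$ and $\sum_{n\in\mathbb Z}\chi(y-n)=1$. For $\al=(m,n)\in\{1,2,3\}\times\mathbb Z$, let $x'$ denote the two coordinates other than $x_m$, and put
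\[
 \chi^\al(x):=\chi(x_m-n),\qquad\si^\al(t,x'):=\int\chi^\al|u(t)|^2dx_m.
\]
Let $h^{\al,l}(t,x')$ be the maximizer of Lemma \ref{L:obs} for $(\si^\al(t),\te_l)$. Only finitely many of them are non-zero on $J$. Define
\[
 a:=-\frac1{3L}\sum_{\al,l}\chi^\al h^{\al,l},\qquad Y(t):=\int|a||u|^2=\frac1{3L}\sum_{\al,l}\int h^{\al,l}\si^\al.
\]
By \eqref{hbd} and Lemma \ref{L:obs},
\begin{equation}\label{abd}
 |\na a|^2\lec|a|\le1,\qquad\|a\|_1\le Y/\te_L,\qquad\|\na^2a\|_6^6\lec\|\na^2a\|_1\lec\te_L^{-3}\|u\|_6^6.
\end{equation}

\subsection{Propagation of smallness}
We claim that for all $t\in J$ and $x\in\R^3$,
\begin{equation}\label{small}
 Y(t)\le\ga,\qquad\int_{B(x,r)}|u(t)|^2\le\ga r^2\quad(r\ge\ga).
\end{equation}
Let $q\in L^2$ be independent of time, with $0\le q\le2$ and Lipschitz constant $p$. From $\p_t|u|^2=-\operatorname{div}j(u)$ we get
\[
 \big|\p_t\|qu\|_2^2\big|\le4p\|qu\|_2\big(\|w\|+M1_{\{t\text{ not good}\}}\big)+4p\sqrt\zeta\,\|q\|_2\|u\|_6.
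\]
Since $\int_J\|u\|_6\,dt\lec1$, integration gives
\begin{equation}\label{flux}
 \sup_J\|qu\|_2\lec p+\eta\big(1+\|q\|_3+(p\|q\|_2)^{1/2}\big).
\end{equation}
The choice $q(y)=(2-p|y-x|)_+$ with $p=\ga^3/r$ proves the second bound in \eqref{small}.

For the first, fix $t$ and take $q(y):=\sup_x(|a(t,x)|^{1/2}-\ga|x-y|)$, so that $p=\ga$ and $Y(t)\le\|qu(t)\|_2^2$. By \eqref{abd}, the function $|a(t)|^{1/2}$ is $O(1)$-Lipschitz. If its value $r$ at $x$ exceeds $\ga|x-y|$, then it is at least $r/2$ on $B(x,cr)\subset B(y,2r/\ga)$. Hence $q\lec\ga^{-3}\fM|a(t)|^{1/2}$, and $\|q\|_2\lec\ga^{-3}(Y(t)/\te_L)^{1/2}$. Now \eqref{flux} gives $Y(t)^{1/2}\lec\ga$ if $\eta$ is small. This proves \eqref{small}.

By \eqref{small}, \eqref{hbd} and the choice of $\ga$, we may assume that $\|\na a\|_3\le1$ and that all the $h^{\al,l}$ are as small as we wish in $C^1$. In particular Lemma \ref{L:obs}(4) and Lemma \ref{L:sq} apply. Also, $\si^\al$ has mass $O(\ga)$ on unit squares, and
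\begin{equation}\label{heat}
 (|u|^2)_s\lec\ga(1+s^{-3/2}).
\end{equation}

\subsection{Adaptedness}
We show that $a(t)$ is a weight which is $\nu$-adapted to $u(t)$. Up to an arbitrarily small error, $\na^2a$ equals $-\frac1{3L}\sum\chi^\al\na^2h^{\al,l}$. The projections onto the three coordinate planes add up to twice the identity. So by \eqref{hbd} this matrix lies between $-\frac1{15}$ and $\frac{11}{15}$, and $a$ is a weight.

Suppose that $\int_{B(x,r)}|u|^2\ge\nu r^2$. Then $r<\ga$ by \eqref{small}. Take $N$ large in terms of $\nu$. If $|x_m-n|\le N$, the average of $\si^\al$ on $B(x',Nr)$ is $\gec e^{-N}N^{-2}\nu$, which exceeds $C_0\te_0$. So $\De h^{\al,l}=-1$ on this disc for every $l$. There $\na^2h^{\al,l}$ is bounded and harmonic, so its oscillation on $B(x',r)$ is $O(1/N)$. The remaining indices $n$ contribute $O(e^{-N})$, and $\chi^\al$ oscillates by $O(\ga\chi^\al(x))$ on the ball. This proves (A1).

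For (A2) with $s\ge1$, use $|\na\De a_{ks}|\lec s^{-3/2}$ and \eqref{heat}. For $s\le1$, write
\[
 1-\De a=\frac1{3L}\sum\chi^\al(1+\De h^{\al,l})+\frac1{3L}\sum(\De\chi^\al)h^{\al,l}.
\]
The last sum is $O(1)$-Lipschitz, so \eqref{heat} suffices for it. In the first sum, $1+\De h^{\al,l}$ is bounded and vanishes in the corresponding set $\Omega$. With the corresponding $\varrho=\varrho(x')$, and using \eqref{sq1}, we get
\begin{gather*}
 \big|\na(\chi^\al(1+\De h^{\al,l}))_{ks}\big|\lec s^{-1/2}\chi^\al e^{-\varrho^2/8ks},\\
 \chi^\al(|u|^2)_{2s}\lec s^{-1/2}\si^\al_{2s}\lec\te_0s^{-1/2}(1+\varrho^2/s).
\end{gather*}
As $\sum_\al(\chi^\al)^{1/2}\lec1$, the contribution to (A2) is $O(\te_0^{1/2}s^{-3/4})$. This proves (A2).

Finally, $\|z\|_{L^2(B(x,r))}\lec\zeta r$ and $(|z|^2)_{2s}\lec\zeta^2s^{-1/2}$. So $a$ is also $2\nu$-adapted to $w$.

\subsection{Motion of the weight}
By Lemma \ref{L:obs}(2), each $h^{\al,l}$ is Lipschitz in $t$ with values in $H^1$. For a.e.\ $t$, the same lemma gives
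\begin{equation}\label{sign}
 \int\na\dot a\cdot j(u)=-\frac1{3L}\sum\int\dot h^{\al,l}\dot\si^\al\le-\cD,\qquad\cD:=\frac1{3L}\sum\te_l\|\dot h^{\al,l}\|_{H^1}^2.
\end{equation}
A disc on which the average of $\si^\al$ exceeds $C_0\te_l$ keeps this property at nearby times. Hence $\dot h^{\al,l}$ is harmonic in the corresponding $\Omega$.

Put $\cR(b):=\iint|\De b_{ks}|^2|u_s|^2$. For a finite sum $b=\sum_\al\chi^\al g^\al(x')$ we have
\begin{equation}\label{R}
 \cR(b)\lec\sum_\al\Big(\ga\|g^\al\|_{H^1}^2+\iint|\De g^\al_{ks}|^2\si^\al_s\Big).
\end{equation}
Indeed, by \eqref{heat} the range $s\ge1$ contributes $O(\ga\|\na b\|_2^2)$. For $s\le1$,
\[
 |\De b_{ks}|^2\lec\sum_\al\chi^\al\big(|\De g^\al_{ks}|^2+|g^\al_{ks}|^2\big),\qquad\int\chi^\al|u_s|^2dx_m\lec\si^\al_s.
\]
On unit squares $\si^\al_s$ has $L^2$ norm $O(\ga s^{-1/2})$. The embedding $H^1\subset L^4$ on each square gives $\int|g^\al_{ks}|^2\si^\al_s\lec\ga s^{-1/2}\|g^\al\|_{H^1}^2$, and \eqref{R} follows.

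By \eqref{R}, \eqref{sq2} and Lemma \ref{L:obs}(1), we have $\cR(a)\lec Y$. For $\dot a$ we use that $\sum_l(y/\te_l)(1+y/\te_l)^{-2}\lec1$ for all $y\ge0$. By Cauchy--Schwarz,
\[
 \Big|\sum_l\De\dot h^{\al,l}_{ks}\Big|^2\si^\al_s\lec\sum_l\te_l\,|\De\dot h^{\al,l}_{ks}|^2(1+\si^\al_s/\te_l)^2.
\]
So \eqref{R} and \eqref{sq3}, with $\ga\le\te_L/L$, give $\cR(\dot a)\lec\cD/L$. Inserting these bounds into \eqref{V2}, and using \eqref{abd} and \eqref{sign}, we obtain
\begin{equation}\label{Vbd}
 |\cV_a(u)|\lec\sqrt\ga\,\|u\|,\qquad\cV_{\dot a}(u)\le-\cD+C(\cD/L)^{1/2}\|u\|\le C\|u\|^2/L.
\end{equation}

We also need a version of the last bound which does not see the size of $z$:
\begin{equation}\label{Vdot}
 \cV_{\dot a}(u)\le C(d(w)^2+\zeta^2)/L+C\te_L^{-1}\|u\|_6^2\|\na z\|_3^2.
\end{equation}
In \eqref{V2}, split $\De u_s=\De w_s+\De z_s$. By \eqref{CM}, the part with $z$ is $O(\|\na\dot a\|_2\|u\|_6\|\na z\|_3)$, and $\|\na\dot a\|_2^2\lec\cD/\te_L$. So it suffices to prove
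\[
 \iint|\Im(\bar u_s\De w_s)|^2/|u_s|^2\lec d(w)^2+\zeta^2,
\]
where the integrand is $0$ if $u_s=0$. This estimate is invariant under the symmetries, so we may write $w=W+v$ with $\|v\|\le2d(w)$. The term with $\De v_s$ contributes $O(\|v\|^2)$. For the other term, note that $W_s|\Im u_s|\le|u_s||(v+z)_s|$. Also, with $\rho:=1+|x|+\sqrt s$, we have $|\De W_s|=(W^5)_s\lec\rho^{-3}$ and $W_s\gec\rho^{-1}$. So that term is controlled by
\[
 \iint\rho^{-4}|(v+z)_s|^2\lec\int|x|^{-2}|\fM(v+z)|^2\lec\|v+z\|_{L^{6,2}}^2.
\]
This proves \eqref{Vdot}.

\subsection{Conclusion}
The function $V(t):=\cV_{a(t)}(u(t))$ is Lipschitz, and $\dot V=F_a(u)+\cV_{\dot a}(u)$ a.e. By Lemmas \ref{L:k} and \ref{L:ad} and by \eqref{Vbd},
\begin{equation}\label{crude}
 \dot V\le\tfrac72\|u\|^2-\tfrac54\|u\|_6^6=\tfrac14\big(30E(u)-\|u\|^2\big),\qquad|V|\le\tfrac\beta4\|u\|.
\end{equation}
This proves part (1).

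In part (2) we have $\|u\|_6^6=3\|w\|^2-6\cE$, so \eqref{crude} gives $\dot V\le-\frac15\|w\|^2+C(1+M^2)$. Hence $\dot V\le-\frac1{10}\|w\|^2$ when $\|w\|$ exceeds some $B(M)$. The times which are not good cause a total error $O((1+M^2)\zeta^2)$.

It remains to consider good times with $\|w\|\le B(M)$. There \eqref{forms}, \eqref{abd} and \eqref{Vdot} give
\[
 \dot V\le F_a(w)+Cd(w)^2/L+o(1),\qquad E(w)\le\cE+o(1),
\]
where $o(1)\to0$ uniformly as $\zeta\to0$. If $D(w)>\ka$, then Lemma \ref{L:var}, with $D(w)$ in place of $\ka$, gives $\dot V\le-c_V(D(w))\|w\|^2$. If $D(w)\le\ka$, then \eqref{nearW} gives $\dot V\le Cd(w)+o(1)$. Finally, at any time with $D(w)<1$, \eqref{forms} and \eqref{nearW} give $|V|\le Cd(w)+o(1)$. Integration over $J$ proves part (2). \qed

\section{Averaged bound for global solutions}\label{S:global}
To prove Proposition \ref{P:avg}, let $\eta_0$ correspond to $\ka=\frac12$ and $\beta=\frac1{100}$. We may assume that $t_0=0$ and $R=1$. Put
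\[
 G(t):=\int_0^t\|u\|^2dt',\qquad\Lambda(t):=1+\int_0^t\|u\|\,dt'\le1+\sqrt{tG(t)}.
\]
Proposition \ref{P:vir}(1), applied after rescaling by $\Lambda(t)^{1/2}$, gives
\[
 G\le30E(u)t+\tfrac1{100}\Lambda(\dot\Lambda+\|u(0)\|).
\]
Suppose that $G(t_1)\gg(1+\|u(0)\|^2)t_1$ for some $t_1\ge1$. On $[t_1,2t_1]$ the terms with $E(u)$ and $\|u(0)\|$ add up to at most $G/2$. So $\dot\Lambda\ge50G/\Lambda$ there. Then $\dot G=\dot\Lambda^2\ge3G\dot\Lambda/\Lambda$, so that $G/\Lambda^3$ is non-decreasing. Hence
\[
 \frac1{\Lambda(t_1)}\ge\int_{t_1}^{2t_1}\frac{\dot\Lambda}{\Lambda^2}\,dt\ge\frac{50\,t_1G(t_1)}{\Lambda(t_1)^3}.
\]
This contradicts $\Lambda(t_1)^2\le4t_1G(t_1)$. \qed

\section{Dynamics in the ejection mode}\label{S:eject}
The proof of Proposition \ref{P:ej} follows the modulation analysis of \cite{NS,NR}, with translations and $z$ added.

If $d(\fy)<\de_0\ll1$, the implicit function theorem gives a unique nearest ground state $SW$, depending continuously on $\fy$. Then $\fy=S(W+v)$, with $v\perp\cT$ and $\|v\|=d(\fy)$. Take $\de_X\ll\de_0$, and put
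\[
 \ell(\fy):=\min\big(\de_X,\max(|\la_+(v)|,|\la_-(v)|)\big)
\]
if $d(\fy)<\de_0$, and $\ell(\fy):=\de_X$ otherwise.

Suppose that $E(\fy)\le E(W)+2\ep^2$, with $\ep\le\de_X$. We have $D(\fy)=2\LR{W,v}+\|v\|^2$. So the expansion of $E$, together with \eqref{coer} and the lower bound for $\cQ$ on $\cT^\perp$, gives
\begin{equation}\label{dd}
 d(\fy)<\de_0\implies d(\fy)\lec\ep+\max|\la_\pm(v)|,\quad d(\fy)\lec\ep+|D(\fy)|.
\end{equation}
In particular $\ell(\fy)=\de_X$ if $d(\fy)\ge\de_0/2$, so $\ell$ is continuous in this range of energies.

By the compactness of optimizing sequences for the Sobolev inequality \cite{Li}, $d(\fy)<\de_0$ holds whenever $\ep+|D(\fy)|$ is small. Hence $\ell(\fy)\le\frac12C_1(\ep+|D(\fy)|)$ for a large absolute $C_1$. This inequality is trivial when $|D(\fy)|\ge1$. In view of \eqref{Ew}, part (1) follows.

Where $\ell(t)<\de_X$, write $w=S(W+v)$ with parameters $(\vartheta,r,y)$, and define $\tau$ by $\dot\tau=r^{-2}$. Then
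\[
 \p_\tau v=\cA v-\Big(i\vartheta_\tau-\frac{r_\tau}r\big(\tfrac12+x\cdot\na\big)-\frac{y_\tau}r\cdot\na\Big)(W+v)+\mathcal N,\qquad\|\mathcal N\|_{6/5}\lec\|v\|^2+\ep^2,
\]
where $\mathcal N$ includes the contribution of $f(w+z)-f(w)$. The condition $v\perp\cT$ is $L^2$ orthogonality to $\De\cT$, whose elements are smooth and decay like $|x|^{-5}$, with the corresponding decay of derivatives. So the parameters are $C^1$. Testing the equation against $\De\cT$ and $ig_\mp$ gives
\begin{equation}\label{mod}
 |\vartheta_\tau|+|r_\tau/r|+|y_\tau/r|\lec\|v\|+\ep^2,\qquad\p_\tau\la_\pm=\pm\mu\la_\pm+O(\|v\|^2+\ep^2).
\end{equation}

If $\ep\le\ell<\de_X$, the last error is $O(\de_X\ell)$ by \eqref{dd}. There are two cases. Where $|\la_-|>|\la_+|$, we have $\p_\tau\log\ell=-\mu+O(\de_X)$. If $|\la_+|\ge|\la_-|$, this inequality persists, and $\p_\tau\log\ell=\mu+O(\de_X)$ until $\ell$ reaches $\de_X$. In the second case the parameters move by $O(\int\ell\,d\tau)=O(\ell)$. This proves (2), whose hypothesis excludes the first case.

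In the situation of (3), property (P) near the ground states shows that $\tau\to\I$ as $t\to T_+(u)$. Each of the two cases then contradicts $\ep\le\ell<\de_X$. \qed

\section{One-pass lemma}\label{S:onepass}
If the conclusion of Proposition \ref{P:one} fails, there are $t_a<t_b$ in $J$ with
\[
 \ell(t_a)=\ell(t_b)=C_1\ep,\qquad\ell>C_1\ep\ \text{ on }(t_a,t_b).
\]
By Proposition \ref{P:ej}(1), $D(w)$ has a constant sign on $[t_a,t_b]$. We derive a contradiction when $\ep$ is below an absolute constant.

\subsection{Blow-up region}
Suppose that $D(w)>0$. Let $\ka<\de_X/(2C_1)$ be a small absolute constant, let $\ep\ll\min(\ka,c_V(\ka))$, and put
\[
 \Gamma:=\int_{[t_a,t_b]\cap\{D(w)>\ka\}}c_V(D(w))\|w\|^2dt.
\]
Consider the components $I$ of $\{t\in[t_a,t_b]\mid\ell<\de_X\}$ on which $\min\ell\le C_1\ka$. They cover $\{D(w)\le\ka\}$, as well as $t_a$ and $t_b$. Let $r_I$ be the scale at a minimum point of $\ell$ in $I$. From that point, Proposition \ref{P:ej}(2) applies in each direction leading into $[t_a,t_b]$. It gives
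\[
 \int_{I\cap\{D(w)\le\ka\}}d(w)\,dt\lec\ka r_I^2,\qquad|I|\lec r_I^2\log\frac1\ep,\qquad|I\cap\{\ell\ge\de_X/2\}|\gec r_I^2.
\]
On the last set $D(w)\ge\de_X/(2C_1)$. So $\sum r_I^2\lec\Gamma$, with a constant independent of $\ka$. Consequently $\int_{t_a}^{t_b}\|w\|dt\le C(\ka)\Gamma\log(1/\ep)$.

Admissibility is scale invariant, so we may rescale to $\Gamma=\sqrt\ep$. Then $\int\|w\|dt<1$ for small $\ep$. Moreover, $u(t_a)$ is within $O(\ep)$ in $L^6$ of a ground state of scale $O(\ep^{1/4})$. So $\|u(t_a)\|_{L^2+L^6}<\eta(\ka,\frac12)$ for small $\ep$. If $\zeta_0(\ep,M)\le\zeta(\ka,\frac12,M,\ep)$, then Proposition \ref{P:vir}(2) gives
\[
 \Gamma\lec\ka\sum r_I^2+\ep\lec\ka\Gamma+\ep.
\]
For small $\ka$ this reads $\sqrt\ep\lec\ep$, which is false for small $\ep$.

We fix $\zeta_0(\ep,M)\ll\ep^2$ subject to the above condition. We also require $\zeta_0(\ep,M)\le\zeta_0(\ep_B,M)$ for $\ep\le\ep_B$, so that $\ep$-admissible pairs are $\ep_B$-admissible.

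\subsection{Scattering region}
Suppose that $D(w)<0$. Let $\de_1\ll\de_X$ be a small absolute constant. After applying a symmetry, $W$ is the ground state nearest to $w(t_a)$, and $t=0$ is the first time after $t_a$ at which $\ell=\de_1$. By Proposition \ref{P:ej}(2), there is an integer $T\sim\log(\de_1/\ep)$ such that
\[
 \|w(t)-W\|\lec\de_1e^{\mu t/2}\qquad(-T\le t\le0).
\]
By \eqref{Ual}, we can choose $\al=O(\de_1)$ with $\la_+(w(0)-U^\al(0))=0$. Put $y_n:=(w-U^\al)(n-T)$ for $0\le n\le T$. By (P) and the smoothness of the time one map,
\[
 y_{n+1}=e^{\cA}y_n+e_n,\qquad\|e_n\|\lec\de_1e^{\mu(n-T)/2}\|y_n\|+\ep^2.
\]
Solve for $\la_+(y_n)$ backward from $n=T$, and for the other components forward from $n=0$, using \eqref{lin}. This gives
\[
 \max_n\|y_n\|\lec T\|y_0\|+\sum_{n<T}(T-n)\|e_n\|\lec Te^{-\mu T/2}+\de_1\max_n\|y_n\|+T^2\ep^2.
\]
Hence $\|w(0)-U^\al(0)\|\to0$ as $\ep\to0$.

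Since $D(w(0))\le-\de_1/C_1$, we get $-\al\sim\de_1$. So $U^\al$ is a translate of $\overline{W^-(-t)}$ by a bounded time. It has bounded $L^{10}$ norm on $[0,\I)\times\R^3$. It never meets $\cW$ and tends to $0$ in $L^6$, so $d(U^\al(t))\ge c(\de_1)>0$ for $t\ge0$. By (P), $d(w(t_b))\ge c(\de_1)/2$ for small $\ep$. This contradicts $d(w(t_b))\lec\ep$. \qed

\section{Long-time behavior away from the ground states}\label{S:far}
We come to Proposition \ref{P:far}. By Proposition \ref{P:one}, the set $\{\ell\le C_1\ep_B\}$ is empty or an interval. By Proposition \ref{P:ej}(3), it does not extend to $T_+(u)$. After increasing $t_0$, we therefore have
\[
 |D(w(t))|\ge\ep_B\qquad(t_0\le t<T_+(u)).
\]
We take $\ep_\star$ small in terms of $\ep_B$.

\subsection{Blow-up after ejection}
Suppose that $D(w)\ge\ep_B$ and $T_+(u)=\I$. By Proposition \ref{P:avg} there is $B$ such that $\int_{t_0}^t\|w\|dt'<Bt$ for all large $t$, and $\|u(t)\|\le B$ for arbitrarily large $t$.

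We use Proposition \ref{P:vir}(2) with $\ka=\ep_B/2$ and $\de=\beta$. Choose $t_a$ with $\|u(t_a)\|\le B$, so large that $\|z\|_{Z([t_a,\I))}\le\zeta$. Then choose $t_b\gg t_a$ with $\|u(t_b)\|\le B$. After rescaling by $(Bt_b)^{1/2}$ all the hypotheses hold, and we obtain
\[
 c_V(\ep_B)\|W\|^2(t_b-t_a)\le\beta(1+2B)Bt_b.
\]
This is false if $\beta$ is small.

\subsection{Scattering after ejection}
We use two results on solutions with $\|U(0)\|<\|W\|$. If $E(U)<E(W)$, then $U$ is global and belongs to $L^{10}(\R^{1+3})$ \cite[Theorem 1.1]{SZ}. If $E(U)=E(W)$, then $U$ is global and scatters in at least one time direction \cite[Theorem 1.1]{CW}.

\begin{lem}\label{L:scat}
For $\ka>0$ there are $\ep,B>0$ such that $\|U\|_{L^{10}(J\times\R^3)}\le B$ for every solution with $E(U)\le E(W)+2\ep^2$ and $D(U)\le-\ka$ on a compact interval $J$.
\end{lem}
\begin{proof}
Otherwise there are solutions $U_n$ on intervals $J_n\ni0$, with $\limsup E(U_n)\le E(W)$ and $D(U_n)\le-\ka$, whose $L^{10}$ norms tend to infinity on both sides of $t=0$. Apply Keraani's profile decomposition \cite{Ke} to $U_n(0)$. The profiles and the remainders have norm less than $\|W\|$, and $E(\fy)\ge\|\fy\|^2/3$ for such functions. The energies add up asymptotically.

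If every nonlinear profile has energy below $E(W)$, then all of them belong to $L^{10}(\R^{1+3})$. The usual superposition of nonlinear profiles \cite[Section 4]{KM}, \cite[Section 3]{KV} then bounds $U_n$ in $L^{10}$, a contradiction.

So there is a single profile, of energy $E(W)$, and the remainder tends to $0$ in $\dot H^1$. Its rescaled time parameter is bounded, since otherwise $U_n$ would be small in $L^{10}$ on a half-line. Thus, modulo symmetries, $U_n(0)$ converges to some $U(0)$ with $E(U)=E(W)$ and $\|U(0)\|<\|W\|$. As $U$ scatters in one direction, (P) bounds $U_n$ in that direction. This is again a contradiction.
\end{proof}

Suppose now that $D(w)\le-\ep_B$, and let $U$ be the solution with $U(t_0)=w(t_0)$. By \eqref{Ew}, the lemma applies as long as $D(U)\le-\ep_B/2$. On such an interval, (P) shows that $u$ exists and that $\|w-U\|\le C(B)\ep^2$. This improves the bound to $D(U)\le-3\ep_B/4$. By continuity it holds up to $T_+(U)$. Hence $U\in L^{10}([t_0,\I)\times\R^3)$, and by (P) the same is true of $u$. So $u$ scatters. \qed

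\section{The threshold hypersurface}
It remains to prove Theorem \ref{T2}. We choose absolute constants in the following order: a large $T$, a small $\de_2$, a small $\ep\le\ep_\star$, and $\de_\star=c\ep$ with $c$ small. After changing $\phi$ by less than $\de_\star/2$, it suffices to treat $z=e^{it\De}\phi$ with $\phi\in\cS_0$, on the larger set $\mathcal U:=z(t_0)+B_{2\de_\star}(\cW)$.

\subsection{The three sets}
Let $u(t_0)\in\mathcal U$, with $t_0$ large. Then $\ell(t_0)<C_1\ep$ and $\cE(t_0)\le E(W)+\ep^2/2$. We claim that $(u,z)$ is $\ep$-admissible on $J=[t_0,t_1)$ in each of two cases: when $\|w\|\le\|W\|+1$ on $J$, and when $t_1=T_+(u)=\I$.

By \eqref{cE} and \eqref{rad}, it suffices to show
\[
 \int_{t_0}^t\|u\|^2dt'\le C_\phi(t-t_0)\qquad(t\in J),
\]
since then $\cE$ varies by at most $C_\phi t_0^{-1/2}$. This bound is clear in the first case. In the second, let $r$ be the scale of the ground state nearest to $w(t_0)$. For $t-t_0\le r^2$ use (P). For later times use Proposition \ref{P:avg}, with $R$ a large absolute multiple of $r$.

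Let $\cM$ be the set of data in $\mathcal U$ for which $\ell\le C_1\ep$ on $[t_0,T_+(u))$. Let $\cO_\pm$ be the set of data for which there is $t_1$ with
\[
 \ell<\de_X\text{ on }[t_0,t_1],\qquad\ell(t_1)>C_1\ep,\qquad\pm D(w(t_1))<0.
\]
These three sets cover $\mathcal U$, and $\cO_\pm$ are open.

On $\cO_+$, Proposition \ref{P:one} and a continuity argument show that $\ell>C_1\ep$ and $D(w)<0$ for all $t\ge t_1$. So $u$ scatters by Proposition \ref{P:far}. On $\cO_-$, a global solution would be admissible on $[t_0,\I)$, contradicting the same two propositions. Thus the sets are disjoint and have properties (1)--(3).

By Proposition \ref{P:ej}, the solution $U^\al$ with $\al\ne0$ reaches $\ell=\de_X$, and $D(U^\al)$ has the sign of $\al$. So by (P), $z(t_0)+U^{\mp\al}(0)\in\cO_\pm$ for a fixed $0<\al\ll\de_\star$ and large $t_0$. The curve $z(t_0)+U^{\al'}(0)$, $|\al'|\le\al$, must then meet $\cM$.

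\subsection{An invariant cone}
Let $u(t_0)\in\cM$. Define $t_{n+1}:=t_n+Tr_n^2$, where $r_n$ is the scale of the ground state $S_nW$ nearest to $w(t_n)$. By (P), all $t_n$ lie in $I(u)$, we have $\|u-S_nW\|_{X([t_n,t_{n+1}])}\le C(T)\ep$, and the parameters of $S_{n+1}^{-1}S_n$ are within $C(T)\ep$ of those of the identity.

For another solution $\tilde u$ with data in $\mathcal U$, put $y_n:=S_n^{-1}(\tilde u-u)(t_n)$. As long as $\|y_n\|\le\de_2$, the Strichartz estimate for the difference gives
\[
 \|S_n^{-1}S_{n+1}y_{n+1}-e^{T\cA}y_n\|\le C(T)(\ep+\de_2)\|y_n\|.
\]
The isometry $S_n^{-1}S_{n+1}$ changes the functionals $\la_+$ and $\LR{W,\cdot}$ by at most $C(T)\ep$ in norm. So with $\al_n:=\la_+(y_n)$ and $N:=e^{\mu T}\gg T$, \eqref{lin} yields
\begin{equation}\label{cone}
\begin{gathered}
 \al_{n+1}=N\al_n+O(\|y_n\|),\qquad\|y_{n+1}\|=N|\al_n|+O(T\|y_n\|),\\
 \LR{W,y_{n+1}}=N\al_n\LR{W,g_+}+O(T\|y_n\|).
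\end{gathered}
\end{equation}
Hence each cone $\mathcal C^\pm:=\{y\ne0\mid\pm\la_+(y)\ge\|y\|/2\}$ is mapped into its interior, and in it $|\al_{n+1}|\ge N|\al_n|/2$. On the other hand,
\begin{equation}\label{slow}
 y_{n+1}\notin\mathcal C^+\cup\mathcal C^-\implies\|y_{n+1}\|\le CT\|y_n\|.
\end{equation}

Suppose that $y_n$ lies in $\mathcal C^\pm$ at some step before its norm exceeds $\de_2$. At the first $n$ with $\|y_n\|>\de_2$, we then have
\[
 \pm D\big((\tilde u-z)(t_n)\big)=\pm2\LR{W,y_n}+O(\ep+\|y_n\|^2)\gec\de_2\gg\ep.
\]
By Proposition \ref{P:ej}(1), $\tilde u(t_0)\in\cO_\mp$.

\subsection{Regularity}
Near $u(t_0)$, use the coordinates $u(t_0)+S_0(y+\al g_+)$ with $\la_+(y)=0$. The points with $\pm\al>\|y\|$ lie in $\cO_\mp$. So for each small $y$ some $\al$ gives a point of $\cM$. The cone property, applied at either of two such points, gives $|\al-\al'|\le2\|y-y'\|$. Thus $\cM$ is locally a Lipschitz graph, with $\cO_+$ and $\cO_-$ on its two sides.

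The linearizations at $0$ of the maps $y_n\mapsto y_{n+1}$ also obey \eqref{cone} and \eqref{slow}. Let $\mathcal Z$ be the set of vectors whose linearized orbit avoids both cones. These are exactly the vectors whose orbit is $O((CT)^n)$, so $\mathcal Z$ is a subspace. It is closed, it does not contain $g_+$, and by connectedness it meets every line parallel to $g_+$. So each $y_0$ can be written as $y'+\al g_+$ with $y'\in\mathcal Z$. Here $\|y'\|\lec\|y_0\|$, because $|\la_+(y')|\le\|y'\|/2$.

Now let $\tilde u(t_0)\in\cM$, fix $n$, and let $\|y_0\|$ be small in terms of $n$. Then \eqref{slow} gives $\|y_n\|\le(CT)^n\|y_0\|$. Comparing with the linearized orbit, we get
\[
 |\al|\lec(2CT/N)^n\|y_0\|+C(n)\|y_0\|^2.
\]
So $|\al|=o(\|y_0\|)$, uniformly with respect to the base point in $\cM$. The function defining the graph is therefore uniformly differentiable, and hence $C^1$. \qed

\end{document}
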